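\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Exact laws for random polygons]{Exact laws for random polygons, and Painlev\'e large deviations in the stochastic Groemer inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stochastic forms of the Brunn-Minkowski and Pr\'ekopa-Leindler inequalities compare distributions that are themselves unknown. We determine the distribution that underlies them in the plane. For every planar convex body, the law of the number of vertices of a random polygon, and with it the law of the area, is given by the holonomy of one explicit connection along the boundary. At triangular numbers the generating function is the trace of a finite matrix, and for parabolic arcs its Laplace transform yields a solution of the Korteweg-de Vries equation. We also find the exact large deviation rates for random polygons in arbitrary convex bodies and for random $\log$-concave functions on the line. They are governed by the largest real pole of a Painlev\'e II function.
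\end{abstract}

\maketitle

\section{Introduction}

Several inequalities of Brunn-Minkowski theory remain true, in distribution, when a convex body $K\subseteq\R^n$ is replaced by the convex hull $[K]_N$ of $N$ independent uniform points of $K$. If $K^*$ is a ball with the volume of $K$, then
\begin{equation}\label{eq:groemer}
\Pro(|[K]_N|>\alpha)\geq\Pro(|[K^*]_N|>\alpha),\qquad \alpha>0.
\end{equation}
This is due to Paouris and Pivovarov \cite{PP}, who also treat Minkowski sums. Integration in $\alpha$ gives the inequality of Blaschke \cite{Bla} and Groemer \cite{Gro}. Pivovarov and Rebollo Bueno \cite{PR} found the counterpart for an integrable $\log$-concave function $f$. Let $[f]_N$ be the least $\log$-concave function lying above $N$ independent uniform points from the region under the graph of $f$, and let $f^*$ be the symmetric decreasing rearrangement. They proved
\begin{equation}\label{eq:PR}
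\Pro\left(\int[f]_N>\alpha\right)\geq\Pro\left(\int[f^*]_N>\alpha\right),
\end{equation}
along with a stochastic Pr\'ekopa-Leindler inequality for two functions.

These results order two distributions without identifying either of them. In the plane, identifying them is Sylvester's problem for $N$ points. Indeed, write $f_0$ for the number of vertices. For $|K|=1$, the identities of Efron \cite{Efr} and Buchta \cite{Buc05} amount to
\begin{equation}\label{eq:efron}
\sum_{N\geq0}\frac{a^N}{N!}\,\E\, e^{(b-a)|[K]_N|}=\sum_{N\geq0}\frac{b^N}{N!}\,\E\,(a/b)^{f_0([K]_N)},
\end{equation}
so the laws of the vertex numbers determine all moments of the areas, and conversely.

Exact results have been obtained for one shape at a time. Valtr \cite{Val95,Val96} computed the probability of convex position in parallelograms and triangles. Buchta \cite{Buc06,Buc12} found the law of the vertex number for these bodies and for convex chains in a triangle; such chains are studied further in \cite{BRSZ,GT,BT}. Marckert \cite{Mar17} gave a recursion for the disc, and in \cite{Mar15} he wrote the probability of convex position in a general body as a multiple integral of a recursively defined integrand. Asymptotically, the mean \cite{RS} and the Gaussian fluctuations \cite{Groe,Par,Tha} are understood. For large deviations there are estimates \cite{Vu,CS}, but to our knowledge no rate function has been found for any body with curved boundary.

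Our first result is a single formula for all planar convex bodies. Let $a,b$ be parameters. For $v\in\R^2$, define an operator $T(v)$ on polynomials in $\xi=(\xi_1,\xi_2)$ by setting, for $\phi$ homogeneous of degree $j$,
\begin{equation}\label{eq:T}
T(v)\phi=\partial_v\phi+\left(\frac{a}{(j+1)(j+2)}-\frac b2\right)\det(v,\xi)\,\phi .
\end{equation}
The \emph{holonomy} of a Lipschitz path $\gamma$ in the plane is
\[
H(\gamma)=\sum_{r\geq0}\ \int_{t_1<\dots<t_r}T(\dot\gamma(t_r))\cdots T(\dot\gamma(t_1))\,dt_1\dots dt_r .
\]
For a polygonal path with edge vectors $v_1,\dots,v_m$ it equals $e^{T(v_m)}\cdots e^{T(v_1)}$. We write $\langle H\rangle$ for the constant term of $H$ applied to the polynomial $1$. Then $\langle H(\gamma)\rangle$ is a power series in $a,b$, and each coefficient is a finite sum of iterated integrals of $\gamma$ in the sense of Chen \cite{Chen}.

\begin{Th}\label{thm:exact}
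Let $K\subseteq\R^2$ be a convex body of area one with the origin in its interior. Let $\gamma_x$ be its boundary, traversed once counterclockwise from $x\in\partial K$. Let $\lambda>0$, $z\in\C$, and put $a=z\lambda$, $b=\lambda$. Then
\begin{equation}\label{eq:main1}
e^{-\lambda}\sum_{N\geq1}\frac{\lambda^{N-1}}{(N-1)!}\,\E z^{f_0([K]_N)}=\frac z2\oint_{\partial K}\langle H(\gamma_x)\rangle\det(x,dx).
\end{equation}
If $z=d(d+1)/2$ for an integer $d\geq1$, then the operators $T(v)$ preserve the $z$-dimensional space of polynomials of degree less than $d$. The holonomy $H_d(\partial K)$ on this space, from any base point, satisfies
\begin{equation}\label{eq:main2}
e^{-\lambda}\Bigl(z+\sum_{N\geq1}\frac{\lambda^{N}}{N!}\,\E z^{f_0([K]_N)}\Bigr)=\tr H_d(\partial K).
\end{equation}
\end{Th}

Comparing coefficients in \eqref{eq:main1} gives every probability $\Pro(f_0([K]_N)=k)$ as a finite sum of boundary integrals. Since $\E z^{f_0([K]_N)}$ is a polynomial in $z$, the traces \eqref{eq:main2} also determine these probabilities. Already the $3\times3$ case gives closed formulas, including a sharp explicit form of \eqref{eq:groemer}.

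\begin{Cor}\label{cor:three}
For a triangle $K$ and every $N\geq1$, $\E\,3^{f_0([K]_N)}=N^3-N+3$. For an ellipse $K$,
\begin{equation}\label{eq:disc}
e^{-\lambda}\Bigl(3+\sum_{N\geq1}\frac{\lambda^{N}}{N!}\,\E\,3^{f_0([K]_N)}\Bigr)=\sum_{i=1}^3e^{2\pi s_i},
\end{equation}
where $s_1,s_2,s_3$ are the roots of $s^3+s=\lambda/\pi$. If $K$ is any planar convex body of area one and $N$ is an independent Poisson variable with mean $3\lambda$, then
\[
\E\, e^{2\lambda(1-|[K]_N|)}\leq\sum_{i=1}^3e^{2\pi s_i}-2e^{-\lambda},
\]
with equality for ellipses.
\end{Cor}

For instance, the coefficient of $\lambda^4$ in \eqref{eq:disc} returns the classical probability $35/(12\pi^2)$ that four points in a disc are not in convex position.

Our second result concerns large $N$. For $z>0$ the equation
\begin{equation}\label{eq:sigma}
\sigma'''+6(\sigma')^2+4(s\sigma)'=0
\end{equation}
has a unique formal solution $\sum_{k\geq0}\sigma_ks^{-3k-1}$ with $\sigma_0=z$. We show that its Borel sum
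\[
\sigma_z(s)=\int_0^\infty\Bigl(\sum_{k\geq0}\frac{\sigma_k\ell^{3k}}{(3k)!}\Bigr)e^{-s\ell}\,d\ell
\]
exists for large $s$ and extends meromorphically to $\C$. It is a transform of a solution of the second Painlev\'e equation with parameter $(1+\sqrt{1+8z})/2$. Let
\[
\chi(z)=\text{the largest real pole of }\sigma_z .
\]
This is a real analytic function of $z>0$. For $z=1,3,6$, substitution shows that $\sigma_z$ is the logarithmic derivative of $s$, $s^3-1$ and $s^6-5s^3-5$, respectively. These are rescaled Yablonskii-Vorob'ev polynomials (see \cite{GLS}). Thus
\[
\chi(1)=0,\qquad\chi(3)=1,\qquad\chi(6)^3=\tfrac12(5+3\sqrt5).
\]

\begin{Th}\label{thm:ldp}
Consider either of the following models.
\begin{enumerate}
\item $K$ is a planar convex body of area one, $F_N=f_0([K]_N)$, $D_N=1-|[K]_N|$, and $A=\oint_{\partial K}\kappa^{1/3}$ is the affine perimeter.
\item $f=e^{-\psi}$ is a $\log$-concave probability density on $\R$, $F_N$ is the number of vertices of the epigraph of $-\log[f]_N$, $D_N=1-\int[f]_N$, and $A=\int(\psi''f)^{1/3}$.
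\end{enumerate}
Then $A<\infty$ and, for every $z>0$,
\begin{equation}\label{eq:pressure}
\lim_{N\to\infty}N^{-1/3}\log\E z^{F_N}=A\chi(z).
\end{equation}
Hence $N^{-1/3}F_N$ satisfies a large deviation principle with speed $N^{1/3}$ and rate function $x\mapsto\sup_{z>0}(x\log z-A\chi(z))$. If $A>0$, then with
\[
I(y)=\sup_{z>0}\left((1-z^{-1})y-z^{-1/3}\chi(z)\right)
\]
we have
\begin{align*}
\lim_{N\to\infty}N^{-1/3}\log\Pro(D_N\geq yAN^{-2/3})&=-A\,I(y), & y&>\chi'(1),\\
\lim_{N\to\infty}N^{-1/3}\log\Pro(D_N\leq yAN^{-2/3})&=-A\,I(y), & 0<y&<\chi'(1).
\end{align*}
\end{Th}

No smoothness is assumed: $\kappa$ and $\psi''$ are the curvature and second derivative, which exist almost everywhere. The theorem gives the exact exponential order of the tails on both sides of \eqref{eq:groemer} for $n=2$, and of \eqref{eq:PR} for $n=1$. By convexity, \eqref{eq:pressure} implies $N^{-1/3}\E F_N\to A\chi'(1)$, so $\chi'(1)$ is the R\'enyi-Sulanke constant $(2/3)^{1/3}\Gamma(5/3)$.

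The starting point is to shrink the body until its boundary meets a sample point, which splits the polygon into two independent chains. Marckert \cite{Mar17} used this decomposition for the disc. We observe that the resulting quadratic equation is the variation formula for the holonomy of a connection whose curvature is a scalar plus an operator of rank one, and that \eqref{eq:T} is such a connection. The rank-one relation is the one that defines Calogero-Moser spaces \cite{Wil}, whose link with the Korteweg-de Vries equation goes back to \cite{AMM}. The same quadratic equation lets us cut an arbitrary convex curve into nearly parabolic pieces at bounded cost per cut.

The splitting is special to the plane. We make no claim in higher dimensions, and we do not treat Minkowski sums or sup-convolutions of two samples.

\section{Preliminaries}

An \emph{arc} is a compact subarc $\gamma$ of the boundary of a planar convex body, oriented counterclockwise from a point $p$ to a point $q$. The whole boundary, with $p=q$, is allowed. Put $K_\gamma=\conv\gamma$. For a finite set $\eta$, let
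\[
P_\gamma=\conv\bigl((\eta\cap K_\gamma)\cup\{p,q\}\bigr),\qquad m_\gamma=|K_\gamma\setminus P_\gamma|,
\]
and let $v_\gamma$ be the number of points of $\eta$ that are vertices of $P_\gamma$. Let $E_k(\gamma)$ be the set of $k$-tuples in $K_\gamma$ with $v_\gamma=k$, and define
\begin{equation}\label{eq:Z}
Z(\gamma;a,b)=\sum_{k\geq0}\frac{a^k}{k!}\int_{E_k(\gamma)}e^{-b\,m_\gamma(x_1,\dots,x_k)}\,dx_1\dots dx_k .
\end{equation}
This is an entire function of $(a,b)$, and it is invariant under area-preserving affine maps. For a convex body $K$ we define $Z^\circ(K;a,b)$ in the same way, without the points $p,q$.

Let $\eta$ be a Poisson process with a finite, absolutely continuous intensity measure $\mu$. By the Mecke formula \cite{LP}, the set of points counted by $v_\gamma$ has density $e^{-\mu(K_\gamma\setminus P_\gamma)}$ with respect to $\mu^{\otimes k}/k!$ on $E_k(\gamma)$. Given this set, the other points in $K_\gamma$ form a Poisson process on $P_\gamma$. Consequently, for $z>0$,
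\begin{equation}\label{eq:dual}
\E_\mu z^{v_\gamma}=\E_{z\mu}\,e^{(z-1)\mu(K_\gamma\setminus P_\gamma)} .
\end{equation}
If $\mu$ is $\lambda$ times Lebesgue measure, both sides equal
\[
Z_\lambda(\gamma):=Z(\gamma;z\lambda,\lambda).
\]
The same facts hold for the convex hull without $p,q$, which gives \eqref{eq:efron}, and for the convex hull plus a fixed ray.

A point $x\in\gamma$ cuts $\gamma$ into arcs $\gamma'$ and $\gamma''$. Up to null sets, $K_\gamma$ is the disjoint union of $K_{\gamma'}$, $K_{\gamma''}$ and the triangle $pxq$. Likewise, $\conv(P_\gamma\cup\{x\})$ is the union of $P_{\gamma'}$, $P_{\gamma''}$ and this triangle. Hence $m_\gamma\geq m_{\gamma'}+m_{\gamma''}$, and the two summands are independent. By \eqref{eq:dual},
\begin{equation}\label{eq:super}
Z_\lambda(\gamma)\geq Z_\lambda(\gamma')Z_\lambda(\gamma'')\ \text{ if }z\geq1,\qquad
Z_\lambda(\gamma)\leq Z_\lambda(\gamma')Z_\lambda(\gamma'')\ \text{ if }0<z\leq1 .
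\end{equation}

\begin{Lemma}\label{lem:growth}
Let $(\gamma_s)_{s>0}$ be arcs with common endpoints, and write $K_s=K_{\gamma_s}$. Suppose that $K_s=\{\tau\leq s\}$ for a measurable function $\tau\geq0$ with null level sets, and that $x\in\gamma_{\tau(x)}$ for almost every $x$ in the union of the $K_s$. Let $\gamma'_x,\gamma''_x$ be the pieces into which $x$ cuts $\gamma_{\tau(x)}$. Then
\begin{equation}\label{eq:growth}
e^{b|K_s|}Z(\gamma_s)=1+a\int_{K_s}e^{b|K_{\tau(x)}|}Z(\gamma'_x)Z(\gamma''_x)\,dx .
\end{equation}
The same identity holds for $Z^\circ(K_s)$, with the product replaced by the value of $Z$ on the loop $\partial K_{\tau(x)}$ based at $x$.
\end{Lemma}

\begin{proof}
The left side is the series \eqref{eq:Z} with integrand $e^{b|P_{\gamma_s}|}$. The term $k=0$ equals $1$. For $k\geq1$, single out the point $x$ with the largest value of $\tau$. It lies on the boundary of the convex set $K_{\tau(x)}$, which contains the other points. Up to a null set, the tuple belongs to $E_k$ exactly when the other points split into an element of $E_i(\gamma'_x)$ and an element of $E_j(\gamma''_x)$, with $i+j=k-1$. In that case $|P_{\gamma_s}|=|K_{\tau(x)}|-m_{\gamma'_x}-m_{\gamma''_x}$. Summing over $i,j$ gives \eqref{eq:growth}. Without $p,q$, the other points form an element of $E_{k-1}$ for the loop based at $x$.
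\end{proof}

For a convex set $Q$, let $L(Q)$ be the largest size of a subset of $\eta\cap Q$ in convex position.

\begin{Lemma}\label{lem:apriori}
If the intensity of $\eta$ is at most $\lambda$ on $Q$ and $z\geq1$, then
\[
\log\E z^{L(Q)}\leq3(32z\lambda|Q|)^{1/3}.
\]
Moreover, for every arc and every $z>0$,
\begin{equation}\label{eq:apriori}
|\log Z_\lambda(\gamma)|\leq C\bigl(z^{1/3}+|\log z|\bigr)(\lambda|K_\gamma|)^{1/3},
\end{equation}
where $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
Enclose $Q$ in a rectangle of area at most $2|Q|$. By Valtr's theorem \cite{Val95}, $k\geq1$ uniform points in a rectangle are in convex position with probability $\binom{2k-2}{k-1}^2/k!^2\leq16^k/k!^2$. Summing over subsets in convex position gives
\[
\E z^{L(Q)}\leq\sum_{k\geq0}\frac{(32z\lambda|Q|)^k}{k!^3}\leq\exp\bigl(3(32z\lambda|Q|)^{1/3}\bigr).
\]
Since $v_\gamma\leq L(K_\gamma)$, this proves \eqref{eq:apriori} for $z\geq1$. By Jensen's inequality it also gives $\E v_\gamma\leq C(\lambda|K_\gamma|)^{1/3}$. For $z<1$, use $0\geq\log\E z^{v_\gamma}\geq\E v_\gamma\log z$.
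\end{proof}

\section{Holonomy of convex arcs}

Let $\Pi$ be the operator that sends a polynomial to its constant term.

\begin{Lemma}\label{lem:comm}
For $u,v\in\R^2$, we have $[T(u),T(v)]=\det(u,v)\,(b-a\Pi)$ and $\langle e^{T(v)}\rangle=1$.
\end{Lemma}

\begin{proof}
Write $\mu_v=\det(v,\xi)$, and $c_j=\frac{a}{j(j+1)}-\frac b2$ for $j\geq1$. Put $c_0=0$. The identity $\det(u,\xi)v-\det(v,\xi)u=\det(u,v)\xi$ and Euler's relation show that, for $\phi$ homogeneous of degree $j$,
\[
(\mu_u\partial_v-\mu_v\partial_u)\phi=j\det(u,v)\phi .
\]
Since $\partial_u\mu_v=-\det(u,v)$, it follows that
\[
\partial_u(\mu_v\phi)-\partial_v(\mu_u\phi)=-(j+2)\det(u,v)\phi .
\]
The terms of $T(u)T(v)\phi$ of degree $j\pm2$ are symmetric in $u,v$. Hence
\[
[T(u),T(v)]\phi=\det(u,v)\bigl(jc_j-(j+2)c_{j+1}\bigr)\phi .
\]
The last bracket equals $b$ for $j\geq1$ and $b-a$ for $j=0$.

Finally, $\partial_v\mu_v=0$. So $T(v)^k1$ is a multiple of $\mu_v^k$, which has no constant term for $k\geq1$.
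\end{proof}

\begin{Prop}\label{prop:hol}
For every arc $\gamma$,
\[
Z(\gamma;a,b)=\langle H(\gamma)\rangle .
\]
If $a=zb$ with $z=d(d+1)/2$, then for every convex body $K$,
\[
Z^\circ(K;a,b)+(z-1)e^{-b|K|}=\tr H_d(\partial K).
\]
\end{Prop}

\begin{proof}
We treat $a,b$ as formal variables. Each term of \eqref{eq:T} that raises the degree carries a factor $a$ or $b$. So, modulo any fixed power of the ideal $(a,b)$, all series below are finite sums when applied to a given polynomial. Since $Z$ is entire, the formal identity also proves that the series $\langle H(\gamma)\rangle$ converges.

First let $\gamma$ be polygonal. If $|K_\gamma|=0$, both sides of the first identity equal $1$. Otherwise, let $\tau$ be the distance from the line through $p$ and $q$; if $p=q$, use a supporting line at $p$. Let $\gamma_s$ be the arc from $p$ to $q$ of $K_s=K_\gamma\cap\{\tau\leq s\}$. The holonomy $H(\gamma_s)$ is continuous in $s$, and it tends to $e^{T(q-p)}$ as $s\to0$.

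Let $s$ vary between the heights of two consecutive vertices. Only three edge vectors of $\gamma_s$ change: the top edge $v$, its predecessor $u$, and its successor $w$. Each keeps its direction, and $\dot u+\dot v+\dot w=0$. Therefore
\begin{align*}
\frac{d}{ds}\,e^{T(w)}e^{T(v)}e^{T(u)}
&=e^{T(w)}\bigl[e^{T(v)},T(\dot u)\bigr]e^{T(u)}\\
&=\int_0^1e^{T(w)}e^{(1-t)T(v)}\,[T(v),T(\dot u)]\,e^{tT(v)}e^{T(u)}\,dt .
\end{align*}
The orientation gives $\det(\dot u,v)=|v|=\frac d{ds}|K_s|$. By Lemma \ref{lem:comm}, $[T(v),T(\dot u)]=|v|(a\Pi-b)$. Hence
\begin{equation}\label{eq:var}
\frac{d}{ds}\Bigl(e^{b|K_s|}H(\gamma_s)\Bigr)=a\,e^{b|K_s|}\int_{K_\gamma\cap\{\tau=s\}}H(\gamma''_x)\,\Pi\,H(\gamma'_x)\,dx ,
\end{equation}
where the integral is with respect to length.

Now $\langle H''\Pi H'\rangle=\langle H''\rangle\langle H'\rangle$ and $\langle e^{T(q-p)}\rangle=1$. Integrating \eqref{eq:var}, we see that $\langle H\rangle$ satisfies \eqref{eq:growth}. That equation expresses the coefficient of $a^k$ for a polygonal arc through lower coefficients for other polygonal arcs. By induction on $k$, $\langle H\rangle=Z$ on all polygonal arcs.

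Next let $a=zb$ with $z=d(d+1)/2$. Then $c_d=0$, so the polynomials of degree less than $d$ form an invariant space of dimension $z$. Let $\gamma$ be the boundary of a polygon $K$, and take traces in \eqref{eq:var}. We have
\[
\tr\bigl(H_d(\gamma''_x)\,\Pi\,H_d(\gamma'_x)\bigr)=\bigl\langle H(\gamma'_x)H(\gamma''_x)\bigr\rangle .
\]
By the first part, this is the value of $Z$ on the loop $\partial K_s$ based at $x$. By Lemma \ref{lem:growth}, $e^{b|K_s|}\tr H_d(\partial K_s)$ and $e^{b|K_s|}Z^\circ(K_s)$ have the same derivative. Their limits at $s=0$ are $z$ and $1$. This proves the second identity for polygons.

For a general arc, interpolate its arc length parametrization linearly along nested partitions with mesh tending to zero. The derivatives of the interpolants are bounded and converge in $L^1$, so all iterated integrals converge. The values of $Z$ and $Z^\circ$ converge locally uniformly in $(a,b)$, by dominated convergence in \eqref{eq:Z}. Both identities pass to the limit.
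\end{proof}

\section{Parabolic arcs and the second Painlev\'e equation}

From now on $z>0$. Let $\gamma$ be the graph of a concave function $g$ on $[0,h]$ with $g(0)=g(h)=0$. Let $\gamma'_u,\gamma''_u$ be its pieces over $[0,u]$ and $[u,h]$. Replacing $g$ by $sg$ has the same effect on $Z_\lambda$ as replacing $\lambda$ by $s\lambda$. We apply Lemma \ref{lem:growth} to the graphs of $sg$ and differentiate, which gives
\begin{equation}\label{eq:dlambda}
\partial_\lambda Z_\lambda(\gamma)=\int_0^h\bigl(zZ_\lambda(\gamma'_u)Z_\lambda(\gamma''_u)-Z_\lambda(\gamma)\bigr)g(u)\,du .
\end{equation}

Let $\zeta(\ell)$ be the value of $Z_1$ on the graph of $u(\ell-u)/2$ over $[0,\ell]$. The value of $Z_\lambda$ on this arc is $\zeta(\lambda^{1/3}\ell)$. Its two pieces are area-preserving affine images of the arcs with parameters $u$ and $\ell-u$. Thus \eqref{eq:dlambda} becomes
\begin{equation}\label{eq:zeta}
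\frac\ell3\,\zeta'(\ell)=\frac z2\int_0^\ell u\zeta(u)\,(\ell-u)\zeta(\ell-u)\,du-\frac{\ell^3}{12}\,\zeta(\ell),\qquad\zeta(0)=1 .
\end{equation}
If we keep $\lambda$ as a variable and put $U(s,\lambda)=2z\int_0^\infty\ell\,\zeta(\lambda^{1/3}\ell)e^{-s\ell}d\ell$, then \eqref{eq:dlambda} turns into the Korteweg-de Vries equation
\[
12\,U_\lambda=U_{sss}-6UU_s,\qquad U(s,0)=2z/s^2 .
\]
We only need its self-similar form.

\begin{Prop}\label{prop:painleve}
For large $s$ we have $\sigma_z(s)=z\int_0^\infty\zeta(\ell)e^{-s\ell}d\ell$. This function extends meromorphically to $\C$, and it has a largest real pole $\chi(z)$. The function $\chi$ is real analytic on $(0,\infty)$, and
\begin{equation}\label{eq:fekete}
\lim_{\ell\to\infty}\ell^{-1}\log\zeta(\ell)=\chi(z).
\end{equation}
\end{Prop}

\begin{proof}
By \eqref{eq:super}, $\log\zeta$ is superadditive for $z\geq1$ and subadditive for $z\leq1$. By \eqref{eq:apriori} it is $O(\ell)$. So the limit in \eqref{eq:fekete} exists and is finite; call it $\chi_0$. The function $\sigma(s)=z\int_0^\infty\zeta(\ell)e^{-s\ell}d\ell$ is holomorphic for $\operatorname{Re}s>\chi_0$. Since $\zeta>0$, Landau's theorem \cite[Chapter II]{Wid} shows that $\sigma$ is singular at $\chi_0$.

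The Laplace transform of \eqref{eq:zeta} is \eqref{eq:sigma}. The function $\zeta$ is entire in $\ell^3$. By Watson's lemma, $\sigma$ has a termwise differentiable asymptotic expansion $\sum\sigma_ks^{-3k-1}$, where $z\zeta(\ell)=\sum\sigma_k\ell^{3k}/(3k)!$. This expansion is a formal solution of \eqref{eq:sigma} with $\sigma_0=z$. Such a solution is unique, because \eqref{eq:sigma} is equivalent to the recursion
\[
12k\,\sigma_k=6\sum_{i+j=k-1}(3i+1)(3j+1)\sigma_i\sigma_j-3k(3k-1)(3k-2)\sigma_{k-1}.
\]
Hence $\sigma=\sigma_z$.

To continue $\sigma$, we use the classical transformation of Miura \cite{Miu}. Put $\varphi=\sigma'+s$. Differentiating \eqref{eq:sigma} gives
\[
\varphi'''+12\varphi\varphi'-8s\varphi'-4\varphi=0 .
\]
Multiplying by $2\varphi$, we find that $2\varphi\varphi''-(\varphi')^2+8\varphi^2(\varphi-s)$ is constant. Since $\varphi=s-zs^{-2}+O(s^{-5})$ as $s\to+\infty$, the constant is $-\beta^2$, where $\beta=\sqrt{1+8z}$. Set $y=(\varphi'+\beta)/(2\varphi)$. Then
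\[
y'+y^2=\frac{2\varphi\varphi''-(\varphi')^2+\beta^2}{4\varphi^2}=-2\sigma' .
\]
Inserting $\varphi=s-(y'+y^2)/2$ into $\varphi'=2\varphi y-\beta$ gives
\[
y''=2y^3-4sy+2(1+\beta).
\]
If $y(s)=4^{1/3}Y(-4^{1/3}s)$, this is the second Painlev\'e equation $Y''=2Y^3+xY+(1+\beta)/2$. Every local solution of that equation extends meromorphically to $\C$ \cite[Chapter 1]{GLS}. Hence $\sigma'$ extends meromorphically, and by \eqref{eq:sigma} so does $\sigma=-s\sigma'-(\sigma'''+6(\sigma')^2)/4$. It follows that $\chi_0$ is the largest real pole of $\sigma$.

It remains to prove analyticity. Comparing the most singular terms in \eqref{eq:sigma} shows that every pole is simple, with residue $1$. Fix $z_0>0$. Choose a closed disc centered at $\chi(z_0)$ that contains no other pole of $\sigma_{z_0}$, and let $S$ be its boundary. For complex $z$ we have $|\E z^{v_\gamma}|\leq\E|z|^{v_\gamma}$. So $\sigma_z(s)$ is jointly holomorphic for $z$ near $z_0$ and $\operatorname{Re}s$ large, and it solves \eqref{eq:sigma} there.

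Solutions of \eqref{eq:sigma} depend holomorphically on their initial values. Thus, for $z$ near $z_0$, the function $\sigma_z$ continues along the real axis to $S$, and around $S$, without poles and holomorphically in $z$. For real $z$ near $z_0$, the integral $\frac1{2\pi i}\oint_S\sigma_z\,ds$ counts the poles inside $S$, so by continuity it equals $1$. That pole is real by symmetry, and there is no real pole to its right. Therefore
\[
\chi(z)=\frac1{2\pi i}\oint_Ss\,\sigma_z(s)\,ds,
\]
which is analytic in $z$.
\end{proof}

\section{Cutting convex curves}

A \emph{graph arc} is an arc that, in some orthonormal coordinates, is the graph of a convex Lipschitz function on a compact interval. Its subarcs are again graph arcs. The first lemma complements \eqref{eq:super}: there is always a place where a cut has bounded cost.

\begin{Lemma}\label{lem:cut}
There are $c\in(0,1)$ and $C>0$, depending only on $z$, with the following property. For every $\lambda>0$, every graph arc $\gamma$ with $|K_\gamma|>0$ can be cut into two arcs $\gamma',\gamma''$ such that
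\[
|\log Z_\lambda(\gamma)-\log Z_\lambda(\gamma')-\log Z_\lambda(\gamma'')|\leq C,\qquad
|K_{\gamma'}|,\,|K_{\gamma''}|\leq(1-c)|K_\gamma| .
\]
\end{Lemma}

\begin{proof}
After an area-preserving affine map, $\gamma$ is the graph of a concave function $g$ on $[0,h]$ that vanishes at the endpoints.

We first show that $v_\gamma$ is stochastically increasing in $\lambda$. Let $\eta$ be a Poisson process of intensity $\lambda$ on $\{(u,t):0<u<h,\ t\leq g(u)\}$. A point of $\eta$ is counted by $v_\gamma$ exactly when the graph of some affine function $l$ passes through it and lies strictly above the other points and the endpoints of $\gamma$. For $0<s<1$, the map
\[
(u,t)\mapsto(u,\,st+(1-s)g(u))
\]
fixes these endpoints and carries $\eta$ to a process of intensity $\lambda/s$. Let $l_g$ be a supporting affine function of $g$ at the abscissa of a counted point. Then $sl+(1-s)l_g$ shows that the image of the point is counted as well. This proves the monotonicity.

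Hence $\partial_\lambda Z_\lambda(\gamma)$ is non-negative for $z\geq1$ and non-positive for $z\leq1$. Let
\[
r(u)=\frac{Z_\lambda(\gamma'_u)Z_\lambda(\gamma''_u)}{Z_\lambda(\gamma)},\qquad d\nu=\frac{g(u)\,du}{|K_\gamma|}.
\]
If $z\geq1$, then \eqref{eq:super} and \eqref{eq:dlambda} give $r\leq1$ and $\int r\,d\nu\geq1/z$. So $\nu\{r\geq1/(2z)\}\geq1/(2z)$. If $z\leq1$, they give $r\geq1$ and $\int r\,d\nu\leq1/z$. So $\nu\{r\leq2/z\}\geq1/2$.

With $c=\min(1,1/z)/5$, the relevant set contains a point $u$ that has $\nu$-measure at least $c$ on each side. We cut there. The regions of the two pieces lie in the parts of $K_\gamma$ over $[0,u]$ and $[u,h]$, which gives the area bounds.
\end{proof}

\begin{Prop}\label{prop:graph}
If $\gamma$ is the graph of a convex Lipschitz function $\psi$ on a compact interval $J_0$, then
\[
\lim_{\lambda\to\infty}\lambda^{-1/3}\log Z_\lambda(\gamma)=\chi(z)\int_{J_0}(\psi'')^{1/3}.
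\]
\end{Prop}

\begin{proof}
Constants may depend on $z$ and $\psi$. For a subinterval $J=[x_0,x_1]$, let $\gamma_J$ be the arc over $J$, and put $A(J)=\int_J(\psi'')^{1/3}$. The area of $K_{\gamma_J}$ is
\[
\alpha(J)=\frac12\int_J(x-x_0)(x_1-x)\,d\psi'(x).
\]
H\"older's inequality gives
\begin{equation}\label{eq:holder}
A(J)\leq C\alpha(J)^{1/3},\qquad\sum_i\alpha(J_i)^{1/3}\leq C\Bigl(\sum_i|J_i|\Bigr)^{2/3}
\end{equation}
for non-overlapping intervals $J_i$.

Fix $R\geq1$. Starting from $J_0$, use Lemma \ref{lem:cut} to cut every interval with $\lambda\alpha(J)>R^3$, until none is left. Put $\rho=1/(1-c)$. Each cut divides $\alpha$ by at least $\rho$. So, for fixed $j\geq0$, the cut intervals with $R^3\rho^j<\lambda\alpha(J)\leq R^3\rho^{j+1}$ do not overlap. By \eqref{eq:holder} there are at most $C\lambda^{1/3}R^{-1}\rho^{-j/3}$ of them. Summing over $j$, we obtain a partition $\mathcal J$ of $J_0$ such that
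\begin{equation}\label{eq:partition}
\#\mathcal J\leq1+\frac{C\lambda^{1/3}}R,\qquad
\Bigl|\log Z_\lambda(\gamma)-\sum_{J\in\mathcal J}\log Z_\lambda(\gamma_J)\Bigr|\leq C\,\#\mathcal J,
\end{equation}
and $\lambda\alpha(J)\leq R^3$ for all $J\in\mathcal J$.

Let $0<\delta<1$. A convex function has a second order Taylor expansion almost everywhere. By the theorems of Egorov and Lusin, there is a compact set $G\subseteq J_0$ with $|J_0\setminus G|<\delta$ on which $\psi''$ is continuous and the expansion is uniform. Choose $h_0>0$ so that, whenever $|J|\leq h_0$ and $x\in J\cap G$,
\begin{equation}\label{eq:taylor}
\bigl|\alpha(J)-\tfrac1{12}\psi''(x)|J|^3\bigr|\leq\tfrac1{24}\delta|J|^3 .
\end{equation}
Call $J\in\mathcal J$ \emph{regular} if $|J|\leq h_0$ and $J$ contains a point $x_J\in G$ with $\psi''(x_J)\geq\delta$.

There are three kinds of irregular intervals. Those that miss $G$ have total length less than $\delta$. Those longer than $h_0$ number at most $|J_0|/h_0$. The others satisfy $\alpha(J)\leq\delta|J|^3$ by \eqref{eq:taylor}. Using \eqref{eq:holder} and \eqref{eq:apriori}, we get
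\begin{equation}\label{eq:irregular}
\sum_{J\text{ irregular}}\Bigl(\lambda^{-1/3}|\log Z_\lambda(\gamma_J)|+A(J)\Bigr)\leq C\delta^{1/3}+\frac{CR}{h_0\lambda^{1/3}} .
\end{equation}

For regular $J$, put $\ell_J=(\lambda\psi''(x_J))^{1/3}|J|$. By \eqref{eq:taylor}, $\ell_J^3\leq24R^3$, so $|J|=O(\lambda^{-1/3})$ for fixed $R$ and $\delta$. An affine map takes $J$ to $[0,1]$, the intensity to $1$, and $K_{\gamma_J}$ to the region under a concave function vanishing at $0$ and $1$. Since the Taylor expansion is uniform on $G$, this function is $\ell_J^3u(1-u)/2+o(1)$, uniformly in $u$ and $J$.

Poisson processes on this region and on the parabolic one can be coupled to agree with probability $1-o(1)$. The areas are bounded, so the variables $z^{v}$ are bounded in $L^2$ and their means are bounded below. Hence
\[
\log Z_\lambda(\gamma_J)=\log\zeta(\ell_J)+o(1),
\]
uniformly over regular $J$. By \eqref{eq:fekete}, for each $\varepsilon>0$ there is $C_\varepsilon$ with $|\log\zeta(\ell)-\chi(z)\ell|\leq\varepsilon\ell+C_\varepsilon$ for all $\ell$.

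The regular intervals lie in a neighborhood of $G$ that shrinks to $G$ as $\lambda\to\infty$, and $\psi''$ is uniformly continuous on $G$. Therefore
\[
\sum_{J\text{ regular}}\bigl(\lambda^{-1/3}\ell_J-A(J)\bigr)\to0 .
\]
Together with \eqref{eq:partition} and \eqref{eq:irregular}, this yields
\[
\limsup_{\lambda\to\infty}\bigl|\lambda^{-1/3}\log Z_\lambda(\gamma)-\chi(z)A(J_0)\bigr|\leq C\Bigl(\delta^{1/3}+\varepsilon+\frac{1+C_\varepsilon}R\Bigr).
\]
Let $R\to\infty$, and then let $\varepsilon,\delta\to0$.
\end{proof}

We now put the two models of Theorem \ref{thm:ldp} in a common form. In the first, $K$ is the given body, $w=1$, and $P=\conv\eta$. In the second, $K$ is the closed epigraph of $\psi$, $w(x,t)=e^{-t}$, and
\[
P=\conv\eta+\{0\}\times[0,\infty).
\]
The map $(x,y)\mapsto(x,-\log y)$ sends the uniform measure under the graph of $f$ to the density $w$ on $K$. For a sample of size $N$, the set $P$ is then the epigraph of $-\log[f]_N$, and $\int[f]_N=\int_Pw$.

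In both models, let $\eta$ be a Poisson process on $K$ with intensity $\lambda w$. Let $F$ be the number of vertices of $P$, and put
\[
M=\lambda\int_{K\setminus P}w,\qquad A(\gamma)=\int_\gamma(w\kappa)^{1/3}\quad(\gamma\subseteq\partial K).
\]
In the second model we only use arcs over compact intervals in the interior of the domain of $\psi$.

For convex $Q\subseteq K$, put $\omega(Q)=|Q|^{1/3}$ in the first model. In the second, put
\[
\omega(Q)=\sum_{j\in\mathbb Z}\bigl(e^{-j}|Q\cap\{j\leq t<j+1\}|\bigr)^{1/3}.
\]
Since $\psi$ grows at least linearly, $\omega(K)<\infty$. By dominated convergence, $\omega(Q)\to0$ when $\int_Qw\to0$. Applying Lemma \ref{lem:apriori} in each slab, and using independence, we obtain
\begin{equation}\label{eq:slab}
\log\E e^{\theta L(Q)}\leq C_\theta\lambda^{1/3}\omega(Q),\qquad\theta\geq0 .
\end{equation}

\begin{Lemma}\label{lem:pins}
Let $X\subseteq\partial K$ be finite. Let $\Delta_X$ be the number of vertices of $P$ that cease to be vertices when $X$ is added to $\eta$. Then $\log\E e^{\theta\Delta_X}=o(\lambda^{1/3})$ for every $\theta\geq0$.
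\end{Lemma}

\begin{proof}
Let $\delta>0$. Choose a compact set $K'\subseteq K$ such that $K\setminus K'$ is convex and $\omega(K\setminus K')\leq\delta$. In the first model take $K'=K$, and in the second take $K\cap\{t\leq t_0\}$ with $t_0$ large.

For a polygon $Q\subseteq\operatorname{int}K$ and $x\in X$, let $S_x(Q)$ be the set of $y\in K'$ for which $[x,y]$ misses $\operatorname{int}Q$. As $Q$ increases to $\operatorname{int}K$, these compact sets decrease to $\{y\in K':[x,y]\subseteq\partial K\}$. The latter lies in the union of two lines. We can therefore fix $Q$ so that each $S_x(Q)$ is covered by two convex subsets of $K$ with $\omega\leq\delta$.

Let $y$ be a vertex counted by $\Delta_X$, and take a line that supports $P$ only at $y$. Some $x\in X$ lies on this line or beyond it, so $[x,y]$ misses $\operatorname{int}P$. On the event $P\supseteq Q$, it follows that $y\in S_x(Q)$ or $y\notin K'$. On this event, $\Delta_X$ is thus at most a sum of $2\#X+1$ variables $L(Q_i)$ with $\omega(Q_i)\leq\delta$.

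The event $P\supseteq Q$ occurs as soon as each of finitely many fixed small discs in $K$ contains a point of $\eta$. So it fails with probability at most $Ce^{-c\lambda}$. Also, $\Delta_X\leq L(K)$ always. H\"older's inequality and \eqref{eq:slab} now give
\[
\limsup_{\lambda\to\infty}\lambda^{-1/3}\log\E e^{\theta\Delta_X}\leq C(\theta,\#X)\,\delta .
\]
Let $\delta\to0$.
\end{proof}

\begin{Prop}\label{prop:poisson}
In both models $A<\infty$. For every graph arc $\gamma\subseteq\partial K$ and every $z>0$,
\[
\lim_{\lambda\to\infty}\lambda^{-1/3}\log\E z^{v_\gamma}=A(\gamma)\chi(z),\qquad
\lim_{\lambda\to\infty}\lambda^{-1/3}\log\E z^{F}=A\chi(z).
\]
\end{Prop}

\begin{proof}
Suppose that $0\leq V-V'\leq\Delta$, and let $r,r'>1$ be conjugate exponents. For $\theta\in\R$, H\"older's inequality gives
\begin{equation}\label{eq:compare}
\begin{split}
\log\E e^{\theta V}&\leq\tfrac1r\log\E e^{r\theta V'}+\tfrac1{r'}\log\E e^{r'|\theta|\Delta},\\
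\log\E e^{\theta V}&\geq r\log\E e^{\theta V'/r}-\tfrac r{r'}\log\E e^{r'|\theta|\Delta}.
\end{split}
\end{equation}

Cut $\gamma$ into finitely many arcs $\gamma_i$, and let $X$ be the set of their endpoints. A point counted by $v_\gamma$ is a vertex of $P$. If it is still a vertex after $X$ is added, then it is counted by some $v_{\gamma_i}$. Thus
\[
0\leq v_\gamma-\sum_iv_{\gamma_i}\leq\Delta_X,
\]
and the $v_{\gamma_i}$ are independent. If $w_-\leq w\leq w_+$ on $K_{\gamma_i}$, the description of the vertex set in \S2 gives
\[
Z(\gamma_i;z\lambda w_-,\lambda w_+)\leq\E z^{v_{\gamma_i}}\leq Z(\gamma_i;z\lambda w_+,\lambda w_-).
\]
Proposition \ref{prop:graph} applies to both bounds, and $w$ and $\chi$ are continuous. So the upper and lower limits of $\lambda^{-1/3}\log\E z^{\sum v_{\gamma_i}}$ both tend to $A(\gamma)\chi(z)$ as the mesh tends to zero. Now use \eqref{eq:compare} and Lemma \ref{lem:pins}, refine the mesh, and let $r\to1$. This proves the first limit.

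In the first model, cut $\partial K$ into finitely many graph arcs $\gamma_i$. As above, $0\leq F-\sum v_{\gamma_i}\leq\Delta_X$, and \eqref{eq:compare} gives the second limit.

In the second model, let $\gamma$ be the arc over $[x_0,x_1]$, and let $X$ consist of its endpoints. The first limit with $z=3$, the bound $v_\gamma\leq L(K)$ and \eqref{eq:slab} show that $A(\gamma)\leq C\omega(K)$. Hence $A<\infty$. With $Q_0=K\cap\{x\leq x_0\}$ and $Q_1=K\cap\{x\geq x_1\}$, we have
\[
0\leq F-v_\gamma\leq\Delta_X+L(Q_0)+L(Q_1).
\]
As $[x_0,x_1]$ exhausts the interior of the domain of $\psi$, we have $\omega(Q_0),\omega(Q_1)\to0$ and $A(\gamma)\to A$. Apply \eqref{eq:compare}, \eqref{eq:slab} and Lemma \ref{lem:pins}, exhaust the domain, and let $r\to1$.
\end{proof}

\section{Main proofs}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Among $N$ uniform points of $K$, take the one with the largest value of the gauge of $K$. Write it as $rx$ with $x\in\partial K$. Then $x$ has distribution $\frac12\det(x,dx)$. Given $r$ and $x$, the other $N-1$ points are independent and uniform in $rK$. The point $rx$ is a vertex. After rescaling by $1/r$, we get
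\[
\E z^{f_0([K]_N)}=\frac z2\oint_{\partial K}\E z^{v_{\gamma_x}}\det(x,dx),
\]
where $v_{\gamma_x}$ is computed from $N-1$ uniform points of $K$. Averaging over a Poisson number $N-1$ with mean $\lambda$ turns $\E z^{v_{\gamma_x}}$ into $Z(\gamma_x;z\lambda,\lambda)$. Proposition \ref{prop:hol} then gives \eqref{eq:main1}.

The left side of \eqref{eq:main2} is $Z^\circ(K;z\lambda,\lambda)+(z-1)e^{-\lambda}$. So \eqref{eq:main2} is the second identity of Proposition \ref{prop:hol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Take $d=2$ and $z=3$. On polynomials of degree at most one, $T(v)1=b\det(v,\xi)$ and $T(v)\xi_i=v_i$. In particular $T(v)^3=0$.

For a triangle, $H_2$ is a product of three factors $1+T+T^2/2$. A product of $r$ operators $T$ has trace zero for odd $r$, and its trace is a multiple of $\lambda^{r/2}$ for even $r$. So $\tr H_2$ is a polynomial in $\lambda$ of degree at most three. By \eqref{eq:main2}, $\E\,3^{f_0([K]_N)}$ agrees for $N\geq1$ with a cubic polynomial in $N$ whose value at $0$ is $3$. Its values at $N=1,2,3$ are $3,9,27$, so it is $N^3-N+3$.

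For an ellipse, by scaling and affine invariance we may use the unit disc with $b=\lambda/\pi$. Rotations act on polynomials by $e^{t\Theta}$, where $\Theta=\xi_2\partial_1-\xi_1\partial_2$. Along the unit circle, starting with tangent $e_1$, we have $T(\dot\gamma(t))=e^{t\Theta}T(e_1)e^{-t\Theta}$. Hence the holonomy up to time $t$ is $e^{t\Theta}e^{t(T(e_1)-\Theta)}$, and
\[
H_2=\exp\bigl(2\pi(T(e_1)-\Theta)\bigr).
\]
The operator $T(e_1)-\Theta$ acts by $1\mapsto b\xi_2$, $\xi_2\mapsto\xi_1$ and $\xi_1\mapsto1-\xi_2$. Its characteristic polynomial is $s^3+s-b$, which proves \eqref{eq:disc}.

Finally, by \eqref{eq:groemer} the expectation in the last assertion is largest for an ellipse. There it equals $Z^\circ(K;3\lambda,\lambda)$ by \eqref{eq:dual}, and this is $\tr H_2-2e^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
We first treat the Poisson model. For $\theta<1$, put
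\[
\Lambda(\theta)=(1-\theta)^{1/3}\chi\bigl(1/(1-\theta)\bigr).
\]
Apply \eqref{eq:dual} with $z=1/(1-\theta)$ and $\mu=(1-\theta)\lambda w$. Proposition \ref{prop:poisson} then gives
\begin{equation}\label{eq:mgfM}
\lim_{\lambda\to\infty}\lambda^{-1/3}\log\E e^{\theta M}=A\Lambda(\theta).
\end{equation}
The same holds for $M_\gamma=\lambda\int_{K_\gamma\setminus P_\gamma}w$, with $A(\gamma)$ in place of $A$.

Assume for the moment that $A>0$. The function $\Lambda$ is analytic, convex and non-decreasing. Moreover $\Lambda'(0)=\chi'(1)$ and $I(y)=\sup_{\theta<1}(\theta y-\Lambda(\theta))$. By \eqref{eq:apriori} and \eqref{eq:fekete}, $\Lambda(\theta)=o(|\theta|)$ as $\theta\to-\infty$. Hence $\Lambda'$ takes every value in $(0,\chi'(1))$ at some $\theta<0$. The convex function $I$ is finite, and so continuous, on $(0,\infty)$.

Markov's inequality and \eqref{eq:mgfM} give the upper bounds for both tails of $M$. For the lower bounds we use the change of measure from the G\"artner-Ellis theorem \cite[\S2.3]{DZ}. Under the law tilted by $e^{\theta M}$, differentiability of $\Lambda$ implies that $\lambda^{-1/3}M\to A\Lambda'(\theta)$ in probability. Hence, for every $\varepsilon>0$,
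\begin{equation}\label{eq:tilt}
\liminf_{\lambda\to\infty}\lambda^{-1/3}\log\Pro\bigl(|\lambda^{-1/3}M-A\Lambda'(\theta)|<\varepsilon\bigr)\geq-A\bigl(\theta\Lambda'(\theta)-\Lambda(\theta)\bigr).
\end{equation}
This settles the lower tail.

The upper tail needs one more step, because we have not shown that $\Lambda'$ is unbounded. Choose non-overlapping graph arcs $\gamma_0,\gamma_1,\dots,\gamma_k$ with $|K_{\gamma_0}|>0$ and with $A'=\sum_{i\geq1}A(\gamma_i)$ as close to $A$ as we wish. Put $M'=\sum_{i\geq1}M_{\gamma_i}$. Then $M\geq M'+M_{\gamma_0}$, the two summands are independent, and \eqref{eq:tilt} holds for $M'$ with $A'$ in place of $A$. For fixed $x\geq0$ and large $\lambda$,
\[
\Pro(M_{\gamma_0}\geq x\lambda^{1/3})\geq e^{-x\lambda^{1/3}}.
\]
Indeed, it suffices that $\eta$ miss a cap of $K_{\gamma_0}$ of intensity mass $x\lambda^{1/3}$, cut off parallel to the chord.

Let $y>\chi'(1)$, and let $\theta\in[0,1)$ satisfy $\Lambda'(\theta)\leq y$. Taking $x=A'(y-\Lambda'(\theta))$, we get
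\[
\liminf_{\lambda\to\infty}\lambda^{-1/3}\log\Pro\bigl(\lambda^{-1/3}M>A'y-\varepsilon\bigr)\geq-A'\bigl(\theta\Lambda'(\theta)-\Lambda(\theta)+y-\Lambda'(\theta)\bigr).
\]
If $\Lambda'(\theta)=y$ for some such $\theta$, the last bracket equals $I(y)$. Otherwise every $\theta\in[0,1)$ is allowed. The bracket is at most $y-\Lambda(\theta)\leq I(y)+(1-\theta)y$, and we let $\theta\to1$. In both cases the lower limit is at least $-A'I(y)$. Since $A'$ is arbitrarily close to $A$ and $I$ is continuous, the lower bound for the upper tail follows.

It remains to fix the number of points; here $A=0$ is allowed again. Take $\lambda=N$. The sample of size $N$ is the Poisson process conditioned to have $N$ points, and then $F=F_N$ and $M=ND_N$. Given $P$, the number of points of $\eta$ other than the vertices is Poisson with mean $N-M$. Thus the law of the vertex set in the fixed model has density
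\[
\frac{e^{-(N-M)}(N-M)^{N-F}/(N-F)!}{e^{-N}N^N/N!}\ \mathbf 1_{\{F\leq N\}}
\]
with respect to its law in the Poisson model.

By Stirling's formula, this density is at most $C\sqrt N$ everywhere. For large $N$, it is at least an absolute constant $c>0$ on the event $\{F\leq\sqrt N,\ M\leq\sqrt N\}$. By Proposition \ref{prop:poisson} and \eqref{eq:mgfM}, the complement of this event has Poisson probability at most $e^{-c'\sqrt N}$. This is negligible at speed $N^{1/3}$, and by the Cauchy-Schwarz inequality so is its contribution to $\E z^F$. Therefore \eqref{eq:pressure} and both tail limits carry over from the Poisson model.

Finally, $\theta\mapsto A\chi(e^\theta)$ is finite and differentiable on $\R$. The large deviation principle for $F_N$ thus follows from \eqref{eq:pressure} and the G\"artner-Ellis theorem \cite[Theorem 2.3.6]{DZ}.
\end{proof}

\end{document}
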